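\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amsthm,amssymb}

\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\HH{{\mathbb H}}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\D{{\mathcal D}}
\def\H{{\mathcal H}}
\def\f{\varphi}
\def\d{\delta}
\def\l{\lambda}
\def\<{\langle}
\def\>{\rangle}
\def\hj{\hat\jmath}
\def\Ad{{\rm Ad\,}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\begin{document}
\title{Thermal States and the Stress-Energy Tensor\\ in Conformal QFT}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A diffeomorphism covariant net on the circle always has a KMS state w.r.t.\ translations, the geometric state. We prove a converse. Let $\A$ be a strongly additive, local, M\"obius covariant net whose conformal Hamiltonian has finite-dimensional eigenspaces. If $\A$ admits a primary KMS state, then $\A$ has a stress-energy tensor and is diffeomorphism covariant. No growth bound on the eigenspaces and no energy condition on the state are assumed. This characterizes diffeomorphism covariance among strongly additive nets. As a tool, we show that a primary KMS state automatically has a short distance expansion to all orders. The stress-energy tensor is obtained from the term of second order.
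\end{abstract}

\section{Introduction}
We study in this paper which chiral conformal quantum field theories admit thermal equilibrium. A theory is described by a local M\"obius covariant net $\A$ of von Neumann algebras, and an equilibrium state by a KMS state w.r.t.\ translations on the restriction of $\A$ to the real line.

Camassa, Longo, Tanimoto and Weiner investigated these states for diffeomorphism covariant nets. They proved uniqueness in the completely rational case \cite{CLTW1}. They also classified the KMS states of the $U(1)$-current net and of ${\rm Vir}_1$, and found a continuous family on ${\rm Vir}_c$, $c>1$ \cite{CLTW2}. In their setting existence is automatic, since diffeomorphism covariance allows one to pull back the vacuum by the exponential map. Without this symmetry one has the construction of Buchholz and Junglas \cite{BJ,BDL}, which needs a quantitative nuclearity condition and does not guarantee local normality.

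Diffeomorphism covariance amounts to the existence of a stress-energy tensor, that is, of a local density for the generators of the M\"obius group. To derive such a density from general principles is the chiral case of the quantum Noether problem \cite{BDopL,Carpi}. It does not always exist. The derivatives of the $U(1)$-current have none \cite{GLW,Koester}, and infinite tensor products give strongly additive counterexamples \cite{CW}. Carpi and Weiner suggested that some regularity condition might make diffeomorphism covariance automatic \cite[Section 2.2]{CW}.

We shall see that the existence of thermal equilibrium is such a condition. Our main result (Theorem \ref{th:main}) is the following.
\begin{quote}
\emph{A strongly additive M\"obius covariant net is diffeomorphism covariant if and only if the eigenspaces of $L_0$ are finite-dimensional and the net admits a primary KMS state.}
\end{quote}
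The new part is the sufficiency. The necessity combines the geometric state of \cite{CLTW1} with the recent trace class theorem of Henriques and Tener \cite{HT2}.

The proof has three steps. First we show that a primary KMS state $\f$, which a priori is only locally normal, has an asymptotic expansion under small dilations,
\[
\f\circ\d_\l=\omega+\l\eta_1+\l^2\eta_2+\cdots ,
\]
where $\omega$ is the vacuum state. The functional $\eta_2$ defines a field $t$ of weight two. This field need not be a multiple of a stress-energy tensor, as one sees from tensor products of the states in \cite{CLTW2}. In the second step we prove that its zero mode nevertheless dominates the conformal Hamiltonian:
\[
t_0\ \ge\ \frac{\pi^2}{3\beta^2}\,L_0 .
\]
Here we compare the M\"obius symmetry of $\A$ with that of the thermal completion of \cite{SW,Longo,CLTW1}. Strong additivity is used once, to show that the two agree in the scaling limit. The last step is algebraic: such an inequality forces a maximal family of commuting Virasoro subalgebras to carry the whole M\"obius symmetry.

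We also need pointlike fields. We obtain them as scaling limits, following the idea of Fredenhagen and J\"or\ss\ \cite{FJ}, and pass to a vertex algebra as in \cite{RTT}. The construction of a vertex algebra in \cite{HT1} starts from diffeomorphism covariance, so we give a direct argument in Section \ref{se:fields}.

\section{Preliminaries}
\subsection{Nets and KMS states}
We identify $S^1$ with $\RR\cup\{\infty\}$ by $e^{i\theta}=(1+is)/(1-is)$ and put $I_r=(-r,r)$. Scalar products are antilinear in the first argument.

A {\bf M\"obius covariant net} $(\A,U,\Omega)$ is an isotone, local family of von Neumann algebras $\A(I)$ on a separable Hilbert space $\H$, indexed by the intervals of $S^1$. It is covariant under a positive energy representation $U$ of ${\rm PSL}(2,\RR)$ with a unique invariant vector $\Omega$, which is cyclic. We freely use the Reeh-Schlieder and Bisognano-Wichmann properties, Haag duality $\A(I)'=\A(I')$, and inner and outer continuity \cite{GF,FJ}. We write $\omega=\<\Omega,\cdot\,\Omega\>$. The symbols $\tau_a$, $\d_\l$ denote the maps $s\mapsto s+a$, $s\mapsto\l s$ and also the automorphisms they induce. We have $U(\tau_a)=e^{iaP}$ with $P=L_0+\frac12(L_1+L_{-1})$.

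The net is {\bf strongly additive} if $\A(I)$ is generated by the algebras of the two intervals left by removing a point from $I$. It is {\bf diffeomorphism covariant} if $U$ extends to a strongly continuous projective representation of ${\rm Diff}_+(S^1)$ under which $\A$ is covariant, such that a diffeomorphism fixing $I$ pointwise acts trivially on $\A(I)$.

Let $E_n$ be the projection onto $\H_n=\ker(L_0-n)$, and let $V$ be the algebraic sum of the $\H_n$. We say that $\A$ has {\bf finite multiplicities} if every $\H_n$ is finite-dimensional. The {\bf trace class condition} means that ${\rm Tr}\,e^{-sL_0}<\infty$ for all $s>0$.

A {\bf KMS state} is a state $\f$ on the norm closure of $\bigcup_{I\Subset\RR}\A(I)$ such that $a\mapsto\f(x\tau_a(y))$ extends to a bounded continuous function on $0\le\Im z\le\beta$, analytic inside, with value $\f(\tau_a(y)x)$ at $a+i\beta$. It is locally normal \cite[Theorem 1]{TW}. It is {\bf primary} if its GNS representation $(\pi,\hat\H,\Phi)$ is factorial. Since dilations rescale $\beta$, we fix $\beta=2\pi$.

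\subsection{The thermal completion}
Let $\f$ be a primary KMS state, and let $M_a$ be the von Neumann algebra generated by the $\pi(\A(I))$ with $I\Subset(a,\infty)$. Then $(M_0\subset M_{-\infty},\Phi)$ is a standard half-sided modular inclusion. By \cite{Wi,AZ,GLW} it defines a M\"obius covariant net with vacuum $\Phi$, the {\bf thermal completion} \cite[Section 3]{CLTW1}. This net assigns $M_a\cap M_b'$ to $(e^a,e^b)$, and its dilation by $e^a$ implements $\tau_a$. Its vacuum is unique because a primary state is clustering. Diffeomorphism covariance plays no role in the construction.

We apply the M\"obius change of coordinate which sends $e^s$ to
\[
\kappa(s)=2\tanh(s/2),
\]
and call the resulting net $(\B,\hat U,\Phi)$. Thus
\[
\pi(\A(I))\subset\B(\kappa I),\qquad \pi\circ\tau_a=\Ad\hat U(g_a)\circ\pi,
\]
where $g_a$ is the M\"obius map with $g_a(\kappa(s))=\kappa(s+a)$. Objects attached to $\B$ carry a hat when necessary. For $\l>0$ put
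\[
\iota_\l=\Ad\hat U(\d_\l^{-1})\circ\pi\circ\d_\l .
\]
Since $|\kappa(s)|\le|s|$, we have $\iota_\l(\A(I_r))\subset\B(I_r)$. Moreover $\iota_\l$ intertwines $\tau_a$ with $\d_\l^{-1}g_{\l a}\d_\l$, which tends to $\tau_a$ as $\l\to0$.

\subsection{Complex M\"obius transformations}
For $h\ge1$ let $Q_h=\H_h\cap\ker L_1$ be the space of {\bf quasi-primary} vectors. Note that $Q_1=\H_1$. For $u\in Q_h$ and $z$ in the upper half-plane $\HH$, put
\[
u[z]=\Bigl(\frac2{(1-iz)^2}\Bigr)^h\exp\Bigl(\frac{1+iz}{1-iz}L_{-1}\Bigr)u .
\]
These vectors and $\Omega$ span a dense subspace, and
\begin{equation}\label{eq:coherent}
\<u[z],u'[z']\>=\frac{\<u,u'\>}{(i(\bar z-z'))^{2h}},\qquad U(g)u[z]=g'(z)^h\,u[gz].
\end{equation}
The second formula extends $U$ to a representation by contractions of the semigroup of complex M\"obius maps with $g\HH\subset\HH$ \cite{Ol}. It is strongly continuous, and holomorphic along holomorphic families. The map $q(z)=(z+i)/(1+iz)$ takes the unit disc onto $\HH$, and
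\begin{equation}\label{eq:q}
q'(s)^h\,u[q(s)]=e^{isL_{-1}}u\quad(|s|<1),\qquad U(q\d_\l q^{-1})=\l^{L_0}\quad(0<\l\le1).
\end{equation}
We write $u[f]=\int f(s)\,u[s+i0]\,ds$. This is defined for every smooth density $f$ of weight $1-h$ on $S^1$, and $U(g)u[f]=u[g_*f]$ with $g_*f=(g'^{\,h-1}f)\circ g^{-1}$.

\subsection{The jet of a local operator}
Let $\Delta,J$ be the modular operator and conjugation of $(\A(I_1),\Omega)$. For $x\in\A(I_1)$ we call
\[
j(x)=\Delta^{1/4}x\Omega
\]
the {\bf jet} of $x$, and put $j_n=E_nj$. We say that $x$ is {\bf $N$-flat} if $j_n(x)=0$ for $n<N$. The map $j$ has dense range, $\|j(x)\|^2\le\|x\Omega\|\,\|x^*\Omega\|$, and $j(x^*)=Jj(x)$. Since $J$ implements $s\mapsto1/s$, it preserves each $\H_n$ and $Q_h$. A vector fixed by $J$ is called {\bf real}.

The identities below are of the type found in \cite[Section 3]{BDL}.

\begin{lemma}\label{le:jet}
Let $x\in\A(I_1)$ and $g\in{\rm PSL}(2,\RR)$.
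\begin{itemize}
\item[(a)] If $gI_1\subset I_1$, then $j(\Ad U(g)x)=U(qgq^{-1})j(x)$. In particular $j(\d_\l x)=\l^{L_0}j(x)$ for $0<\l\le1$.
\item[(b)] If $gI_1\subset I_1'$, then $\Delta^{-1/4}U(g)x\Omega=U(q^{-1}gq^{-1})j(x)$.
\item[(c)] $e^{-P}x\Omega=U(\tau_iq^{-1})j(x)$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\Lambda_\zeta$ multiply the coordinate $y=(1+z)/(1-z)$ by $e^{2\zeta}$. Then $q=\Lambda_{i\pi/4}$, and $U(\Lambda_\zeta)=\Delta^{-i\zeta/\pi}$ for real $\zeta$. For $0\le\Im\zeta\le\pi/4$, the set $\Lambda_{-\zeta}\HH$ is the half-plane $-2\Im\zeta<\arg y<\pi-2\Im\zeta$.

In case (a), $g$ is a product of dilations of $y$ and of maps $y\mapsto y+b$, $y\mapsto y/(1+by)$ with $b\ge0$. Each of them maps this half-plane into itself. Hence
\[
\zeta\mapsto U(\Lambda_\zeta g\Lambda_{-\zeta})\Delta^{-i\zeta/\pi}x\Omega
\]
is continuous on the strip and analytic inside. It equals $\Delta^{-i\zeta/\pi}U(g)x\Omega$ for real $\zeta$, and (a) follows at $\zeta=i\pi/4$.

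For (b) and (c) use instead $\Lambda_{-\zeta}g\Lambda_{-\zeta}$ and $\tau_i\Lambda_{-\zeta}$. The former maps $\HH$ into itself because $y\mapsto-1/y$ exchanges $I_1$ with $I_1'$ and $\Lambda_{-\zeta}\HH$ with $\Lambda_\zeta\HH$. The latter does so because $\Lambda_{-\zeta}\HH$ lies in the union of $\HH$ and the unit disc.
\end{proof}

For $b\in\A(I_1)'$ and $x\in\A(I_1)$ we obtain
\begin{equation}\label{eq:analytic}
\omega(b\,\d_\l x)=\<\Delta^{-1/4}b^*\Omega,\l^{L_0}j(x)\>.
\end{equation}
The right-hand side is analytic in $|\l|<1$ and bounded by $\|b\|\,\|x\|$. As $\H_0=\CC\Omega$, for self-adjoint $b\in\A(I_1)'$ and $y\in\A(I_\l)$ we also get
\begin{equation}\label{eq:gap}
|\omega(by)-\omega(b)\omega(y)|\le\l\,\|b\Omega\|\,\|y\Omega\| .
\end{equation}
So far we have made no assumption on multiplicities, so all of this applies to $\B$ as well.

\section{Pointlike fields}\label{se:fields}
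In this section $\A$ is a M\"obius covariant net with finite multiplicities.

\subsection{The vertex algebra}
Having dense range, $(j_0,\dots,j_{N-1})$ maps $\A(I_1)$ onto $\bigoplus_{n<N}\H_n$. For a real $u\in Q_h$ and $N>h$ we can therefore choose a self-adjoint $x_u\in\A(I_1)$ with $j(x_u)-u\in\bigoplus_{n\ge N}\H_n$. For $0<\mu\le1$ we define the bounded operators
\[
u^\mu(s)=\mu^{-h}\tau_s\d_\mu(x_u),\qquad u^\mu(f)=\int f(s)\,u^\mu(s)\,ds .
\]
The order $N$ is always taken as large as the estimate at hand requires.

\begin{lemma}\label{le:approx}
For $I\Subset\RR$ and $f\in C_c^\infty(I)$, we have $\|u^\mu(f)\Omega-u[f]\|\le C\mu^{N-h}\|f\|_{C^{N+1}}$.
\end{lemma}
\begin{proof}
For $a\ge\mu$, Lemma \ref{le:jet} gives $e^{-aP}\d_\mu(x_u)\Omega=U(\d_a\tau_iq^{-1})(\mu/a)^{L_0}j(x_u)$. Hence
\[
\|e^{-aP}u^\mu(0)\Omega-u[ia]\|\le C\mu^{N-h}a^{-N}.
\]
For $a<\mu$ this bound holds for each of the two vectors separately. With $\hat f(p)=\int f(s)e^{ips}ds$, apply $\hat f(P)e^{aP}$ on the spectral subspaces $P\le1$ (with $a=1$) and $2^{k-1}<P\le2^k$ (with $a=2^{-k}$), and sum over $k$.
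\end{proof}

\begin{lemma}\label{le:holder}
For each interval $I$ there is $\gamma\in(0,1)$ such that, for every $\chi\in V$,
\[
\|x\chi\|\le C_\chi\|x\|^{1-\gamma}\|x\Omega\|^\gamma,\qquad x\in\A(I).
\]
\end{lemma}
\begin{proof}
Fix $K\Subset I'$. Since $E_n\A(K)\Omega=\H_n$, we may assume $\chi=E_nb\Omega$ with $b\in\A(K)$. The function $w\mapsto xw^{L_0}b\Omega$ is analytic in the unit disc and bounded by $\|x\|\,\|b\|$. By locality it is bounded by $\|x\Omega\|\,\|b\|$ on a fixed boundary arc around $1$. Apply the two-constants theorem on $|w|=\frac12$, and then Cauchy's estimate to the $n$-th coefficient.
\end{proof}

The same bound holds on $\D={\rm span}\bigcup_gU(g)V$, with $\gamma$ now depending on $\chi$. Note that $u[z]\in\D$.

\begin{proposition}\label{pr:fields}
For real $u\in Q_h$ there are operators $u(f):\D\to\H$, linear and continuous in the smooth density $f$, with $u(f)\Omega=u[f]$ and $U(g)u(f)U(g)^*=u(g_*f)$. If ${\rm supp}f\subset I$, then
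\begin{equation}\label{eq:weak}
\<u(\bar f)\psi,y\chi\>=\<y^*\psi,u(f)\chi\>,\qquad y\in\A(I)',\quad\psi,\chi\in\D .
\end{equation}
The modes defined by $u(s)=(d\theta/ds)^h\sum_nu_ne^{-in\theta}$ preserve $V$ and satisfy
\[
u_n^*=u_{-n},\qquad[L_k,u_n]=((h-1)k-n)u_{n+k}\quad(k=0,\pm1).
\]
The space $V$ is a vertex algebra with translation operator $L_{-1}$ and $Y(u,w)=\sum_nu_nw^{-n-h}$.
\end{proposition}
\begin{proof}
First let $f\in C_c^\infty(I)$ with $I\Subset\RR$, and let $\chi\in\D$. For $\mu/2\le\mu'\le\mu$, the two lemmas give
\[
\|(u^\mu(f)-u^{\mu'}(f))\chi\|\le C\mu^{N\gamma-h}\|f\|_{C^{N+1}} .
\]
If $N\gamma>h$, the limit $u(f)\chi=\lim_{\mu\to0}u^\mu(f)\chi$ thus exists and has norm at most $C\|f\|_{C^{N+1}}$. It satisfies \eqref{eq:weak}.

Taking $\psi=\Omega$ in \eqref{eq:weak} shows that $u(f)\chi$ is determined by $u[\bar f]$ and $\chi$. So it is independent of all choices, and the definition extends covariantly to every interval of $S^1$. A partition of unity extends it to all $f$. Rotation covariance gives $u_n\H_m\subset\H_{m-n}$. The relations with $L_k$ follow by differentiating $\<U(g)^*\psi,u(f)\chi\>=\<u(g_*\bar f)\psi,U(g)\chi\>$.

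For $\psi,\chi\in V$ consider
\[
(f,\tilde f)\mapsto\<u(\bar f)\psi,u'(\tilde f)\chi\>-\<u'(\overline{\tilde f})\psi,u(f)\chi\> .
\]
This is a distribution on $S^1\times S^1$. It is supported on the diagonal, by locality of the approximants. Its order is bounded independently of $\psi,\chi$, since $\gamma$ does not depend on them. Hence a fixed power of $w-w'$ annihilates $[Y(u,w),Y(u',w')]$. Finally $Y(u,w)\Omega=e^{wL_{-1}}u$, and the coefficients of these series span $V$ together with $\Omega$. The existence theorem \cite[Theorem 4.5]{Kac} now applies.
\end{proof}

For any $a\in\H_d$ we write $Y(a,w)=\sum_na_nw^{-n-d}$, and we extend $a\mapsto a_n$ linearly. We shall use skew-symmetry $Y(a,w)b=e^{wL_{-1}}Y(b,-w)a$ and the usual formulas
\begin{equation}\label{eq:comm}
[a_m,b_n]=\sum_{l\ge0}\binom{m+d-1}{l}(a_{l+1-d}\,b)_{m+n},\qquad
[L_k,b_n]=\sum_{l\ge0}\binom{k+1}{l}(L_{l-1}b)_{k+n}.
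\end{equation}

\subsection{Three-point functions}
Let $t\in Q_2$ be real, $u\in Q_h$ and $u'\in Q_{h'}$. Then $\<u[z],t(f)u'[z']\>=\int f(s)\,\Theta(\bar z,s,z')\,ds$, where
\begin{equation}\label{eq:three}
\Theta(a,s,b)=\frac{\<u,t_{h'-h}u'\>}{(i(a-b))^{h+h'-2}\,(i(a-s))^{2+h-h'}\,(i(s-b))^{2+h'-h}} .
\end{equation}
Indeed, the two sides agree at $z=z'=i$ by the definition of the modes, hence for all $z=z'$ by covariance. Both are antiholomorphic in $z$ and holomorphic in $z'$, so they agree everywhere.

\begin{lemma}\label{le:pairing}
Let $u,u',t$ be real, and let $f_1,f_2$ be real test functions supported in disjoint closed subintervals of $I_1$. Put $X_\mu=u^\mu(f_1)u'^\mu(f_2)$. Then
\[
\lim_{\mu\to0}\<t,j(X_\mu)\>=(-1)^{h-h'}\<u,t_{h'-h}u'\>\iint\frac{f_1(a)f_2(b)}{(i(a-b))^{h+h'-2}}\,da\,db .
\]
\end{lemma}
\begin{proof}
For small $\mu$ the two factors commute. Lemma \ref{le:approx} then gives $\|(X_\mu-X_{\mu'})\Omega\|\le C\mu^{N-h-h'}$ for $\mu/2\le\mu'\le\mu$. So $X_\mu\Omega$ converges. As $X_\mu$ is self-adjoint, $j(X_\mu)$ converges too, say to $\zeta$.

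Take a real $f\in C_c^\infty(1,\infty)$. In the same way $\xi=\lim t^\mu(f)u^\mu(f_1)\Omega$ exists. We have
\[
\<\xi,u'[z']\>=\<u[f_1],t(f)u'[z']\>=\iint f_1(a)f(s)\,\Theta(a,s,z')\,da\,ds
\]
for $z'$ near $i$, and hence for all $z'\in\HH$. Therefore
\[
\<\Delta^{-1/4}t[f],\zeta\>=\lim\<t^\mu(f)\Omega,X_\mu\Omega\>=\<\xi,u'[f_2]\>=\iiint f_1(a)f(s)f_2(b)\,\Theta(a,s,b).
\]
Analytic continuation of \eqref{eq:coherent} gives $\Delta^{-1/4}t[f]=\int f(s)\,(q^{-1})'(s)^2\,t[q^{-1}s]\,ds$. Thus, for $s>1$,
\[
\<(q^{-1})'(s)^2\,t[q^{-1}s],\zeta\>=\iint f_1(a)f_2(b)\,\Theta(a,s,b)\,da\,db .
\]
Multiply by $s^4$ and let $s\to\infty$. The left-hand side tends to $\<4t[i],\zeta\>=\<t,\zeta\>$, and the right-hand side to the stated value.
\end{proof}

\section{Regularity results}
From now on $\f$ is a primary KMS state of a M\"obius covariant net $\A$.

\subsection{Comparison with the vacuum}
For $I\Subset\RR$ put
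\[
F_I(L)=\sup\{\f(y):\ y\in\A(I),\ 0\le y\le1,\ \omega(y)\le e^{-L}\}.
\]
As $\omega$ is faithful on $\A(I)$, local normality gives $F_I(L)\to0$ for $L\to\infty$. The KMS condition improves this to a rate. No assumption on multiplicities is needed here.

\begin{proposition}\label{pr:tail}
For every $m$ we have $F_I(L)=O(L^{-m})$.
\end{proposition}
\begin{proof}
Take $y$ as in the definition, and put $p=\f(y)$ and $\tilde I=I+[0,1]$. Let $e\in\A(\tilde I)$ be the spectral projection of $\bar y=\int_0^1\tau_s(y)\,ds$ for the half-line $(e^{-L/2},\infty)$. Then $\omega(e)\le e^{-L/2}$, so $\f(e)\le F_{\tilde I}(L/2)$. On the KMS strip consider
\[
k_1(z)=\f((1-e)\tau_z(y)),\qquad k_2(z)=\f(e\,\tau_z(y))-\f(e)p ,
\]
so that $p=\f(e)p+k_1(z)+k_2(z)$.

We have $|k_1|\le1$ on the strip. By the Schwarz inequality,
\[
\int_0^1|k_1(s)|^2ds\le\f((1-e)\bar y(1-e))\le e^{-L/2},
\]
and so $\int_0^1\log|k_1|\le-L/4$. The harmonic measure of the strip at $a+i\pi$ has density $(4\pi\cosh\frac{a-s}2)^{-1}$ on the real axis. Since $\log|k_1|$ is subharmonic and nonpositive, there is $c>0$ with
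\[
|k_1(a+i\pi)|\le\exp(-cLe^{-a/2}),\qquad a\ge0 .
\]

In the exponential coordinate of the thermal completion, $\pi(e)$ and $\pi(\tau_ay)$ are localized in $\exp\tilde I$ and $e^a\exp I$. We apply \eqref{eq:gap} to that net for large $|a|$, and the Schwarz inequality otherwise. This gives $|k_2(a)|\le C_Ie^{-|a|}\sqrt{\f(e)p}$. The values on the upper boundary are the complex conjugates. The Phragm\'en-Lindel\"of theorem for $e^zk_2(z)$ yields
\[
|k_2(a+i\pi)|\le C_Ie^{-a}\sqrt{\f(e)p}.
\]

Now take $a=\log L$. For large $L$ we have $\f(e)\le\frac12$, so
\[
\tfrac12p\le e^{-c\sqrt L}+C_IL^{-1}\sqrt{\f(e)p}.
\]
Hence $F_I(L)\le C_I'\bigl(e^{-c\sqrt L}+L^{-2}F_{\tilde I}(L/2)\bigr)$. This holds for every bounded interval, and finitely many iterations prove the claim.
\end{proof}

\subsection{The short distance expansion}
For the rest of the paper $\A$ has finite multiplicities, unless stated otherwise.

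\begin{lemma}\label{le:flat}
If $x\in\A(I_1)$ is $N$-flat, then $\|\hj(\iota_\l\d_\mu x)\|\le C_N\mu^{N/4}\|x\|$ for all $\l,\mu\in(0,1]$.
\end{lemma}
\begin{proof}
Let $\|x\|=1$ and $L\ge1$. Let $\rho$ be the positive part of the functional $\f\circ\d_\l-e^L\omega$ on $\A(I_1)$. Its support has $\omega$-value at most $e^{-L}$, so $\|\rho\|\le F_{I_1}(L)$. Write $\rho=\<\zeta,\cdot\,\zeta\>$ with $\zeta\in\H$.

Since $\f\circ\d_\l\le e^L\omega+\rho$, the map $e^{L/2}y\Omega\oplus y\zeta\mapsto\iota_\l(y)\Phi$, $y\in\A(I_1)$, is a contraction. We extend it by zero on the orthogonal complement. This gives contractions $v_1,v_2:\H\to\hat\H$ which intertwine $y$ with $\iota_\l(y)$, and
\[
\Phi=\xi+v_2\zeta,\qquad\xi=e^{L/2}v_1\Omega,\qquad\|\Phi-\xi\|^2\le F_{I_1}(L)\le1 .
\]

Let $b\in\B(I_1)'$ with $\|b\|\le1$, and put
\[
k(\mu)=\<\xi,b\,\iota_\l(\d_\mu x)\xi\>=e^L\omega(v_1^*bv_1\,\d_\mu x).
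\]
By \eqref{eq:analytic}, $k$ is analytic in the unit disc, is bounded there by $e^L$, and vanishes to order $N$ at $0$. On $[0,1)$ it is bounded by $\|\xi\|^2\le4$. In the disc slit along $[0,1)$, the unit circle has harmonic measure at most $2\sqrt{|\mu|}$ at the point $\mu$. So $|k|\le4e^2$ for $|\mu|\le L^{-2}$, and there the Schwarz lemma gives $|k(\mu)|\le4e^2(L^2|\mu|)^N$.

For a given $\mu$ choose $L=\mu^{-1/4}$, and put $y=\iota_\l(\d_\mu x)$. By Proposition \ref{pr:tail},
\[
|\<\Phi,by\Phi\>|\le4e^2\mu^{N/2}+3F_{I_1}(\mu^{-1/4})^{1/2}\le C_N^2\,\mu^{N/2}.
\]
For $b=\hat Jy\hat J$, the left-hand side is $\|\hj(y)\|^2$.
\end{proof}

\begin{proposition}\label{pr:expansion}
There are linear maps $R_\l:V\to\hat\H$ such that, for every $m$,
\begin{equation}\label{eq:expansion}
\hj(\iota_\l\d_\mu x)=\sum_{n\le m}\mu^nR_\l j_n(x)+O(\mu^{m+1}\|x\|),\qquad x\in\A(I_1),
\end{equation}
uniformly in $\l\in(0,1]$. Put $R=R_1$. For $v\in\H_n$ we have $Rv\in\bigoplus_{k\le n}\hat\H_k$ and $R_\l v=\l^{n-L_0}Rv$.
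\end{proposition}
\begin{proof}
Let $N=4m+8$. For $v\in\H_n$, $n<N$, choose $x_v\in\A(I_1)$, linear in $v$, with $j(x_v)-v\in\bigoplus_{k\ge N}\H_k$. For $\frac12\le r\le1$ the operator $x_v-r^{-n}\d_rx_v$ is $N$-flat. By Lemma \ref{le:flat}, the vectors $\Psi(\mu)=\mu^{-n}\hj(\iota_\l\d_\mu x_v)$ satisfy
\[
\|\Psi(\mu)-\Psi(r\mu)\|\le C\mu^{m+2-n}\|v\|.
\]
We sum over dyadic scales. For $n\le m$, $\Psi(\mu)$ tends to a limit $R_\l v$, bounded in $\l$, with error $O(\mu^{m+2-n})$. For $n>m$ we get $\mu^n\Psi(\mu)=O(\mu^{m+1})$. Since $x-\sum_{n<N}x_{j_n(x)}$ is $N$-flat, \eqref{eq:expansion} follows. By uniqueness of asymptotic expansions, $R_\l$ does not depend on $m$ or on the choices.

By Lemma \ref{le:jet}(a) for $\B$, we have $\hj(\pi\d_\l x)=\l^{L_0}\hj(\iota_\l x)$. Hence $\l^nRv=\l^{L_0}R_\l v$. As $R_\l v$ stays bounded for $\l\to0$, we get $E_kRv=0$ for $k>n$.
\end{proof}

Taking the scalar product of \eqref{eq:expansion} with $\Phi$, we obtain in the norm of $\A(I_1)_*$
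\begin{equation}\label{eq:eta}
\f\circ\d_\l=\omega+\l\eta_1+\l^2\eta_2+O(\l^3),\qquad\eta_n(x)=\<\Phi,Rj_n(x)\>.
\end{equation}
We define $t\in\H_2$ by $\eta_2(x)=\<t,j(x)\>$.

\begin{lemma}
The vector $t$ is real and quasi-primary.
\end{lemma}
\begin{proof}
It is real because $\eta_2$ is hermitian. Translation invariance of $\f$ gives $\eta_2\circ\tau_s=\eta_2$ on $\A(I_{1/2})$ for $|s|<\frac12$. For real $u\in Q_1$, Lemma \ref{le:jet}(a) and \eqref{eq:q} give $j(u^\mu(s))\to e^{isL_{-1}}u$. So $\<t,e^{isL_{-1}}u\>$ is independent of $s$. Thus $t\perp L_{-1}\H_1$, that is, $L_1t=0$.
\end{proof}

\section{The scaling limit of a KMS state}
In this section $\A$ is moreover strongly additive.

\subsection{The leading term}
\begin{proposition}\label{pr:W}
There is an isometry $W:\H\to\hat\H$ which intertwines $U$ with $\hat U$, such that $E_nRv=Wv$ for $v\in\H_n$.
\end{proposition}
\begin{proof}
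Let $x\in\A(I_{1/2})$. By Proposition \ref{pr:expansion}, as $\l\to0$,
\begin{equation}\label{eq:top}
E_n\hj(\iota_\l x)=\l^{-n}E_n\hj(\pi\d_\l x)\longrightarrow E_nRj_n(x).
\end{equation}
These vectors have norm at most $2^{-n}\|x\|$, because $\iota_\l(x)\in\B(I_{1/2})$. Hence $\hj(\iota_\l x)$ converges in norm, and the bounded family $\iota_\l(x)$ has a weak limit $\iota_0(x)$. By rescaling, this limit exists for every local $x$. The map $\iota_0$ commutes with translations, dilations and adjoints. By outer continuity $\iota_0(\A(I))\subset\B(I)$.

Let $x,y\in\A(I_{1/2})$ and $|a|>2$. For small $\l$ we have $\iota_\l(\tau_ay)\in\B(I_1)'$, and
\[
\f(\d_\l(x^*\tau_ay))=\<\hj(\iota_\l x),\hat\Delta^{-1/4}\iota_\l(\tau_ay)\Phi\>.
\]
The first vector converges in norm and the second weakly. Since $\f\circ\d_\l\to\omega$ on local operators,
\[
\<x\Omega,U(\tau_a)y\Omega\>=\<\iota_0(x)\Phi,\hat U(\tau_a)\iota_0(y)\Phi\>.
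\]
By positivity of the energy this holds for all $a$. By rescaling it holds for all local $x,y$. So $Wx\Omega=\iota_0(x)\Phi$ defines an isometry. As $\|\iota_\l(y)\Phi\|\to\|y\Omega\|$, the convergence $\iota_\l(y)\Phi\to Wy\Omega$ is in norm. Applying $\iota_\l(x)$, we get $Wx=\iota_0(x)W$.

Let $I\Subset\RR$ and $y\in\B(I)$. Then $W^*yW$ commutes with $\A(K)$ for every bounded interval $K$ disjoint from $I$. By strong additivity these algebras generate $\A(I')$. Hence $W^*yW\in\A(I)$.

For the Tomita operators of $\A(I)$ and $\B(I)$ we thus have both $WS\subset\hat SW$ and $W^*\hat S\subset SW^*$. The adjoint of the second relation gives $WS^*\subset\hat S^*W$, so $W$ intertwines the modular groups. As $I$ varies these generate the M\"obius group, so $W$ intertwines $U$ with $\hat U$. In particular $\hj(\iota_0x)=Wj(x)$, and \eqref{eq:top} gives the last assertion.
\end{proof}

\subsection{The thermal two-point function}
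\begin{lemma}\label{le:gram}
There are a linear functional $\varepsilon$ on $Q_1$ and linear maps $b$ from the spaces $Q_h$, $h\ge2$, into one Hilbert space, with the following property. For $u\in Q_h$ and $u'\in Q_{h'}$ with $|h-h'|\le1$,
\[
\<u,t_{h'-h}u'\>-\frac h{12}\<u,u'\>=
\begin{cases}
(-1)^{h+h'}\,\Gamma(h+h'-2)\,\<b(u),b(u')\>&\text{if }h,h'\ge2,\\
\overline{\varepsilon(u)}\,\varepsilon(u')&\text{if }h=h'=1,\\
0&\text{otherwise.}
\end{cases}
\]
\end{lemma}
\begin{proof}
We compute the two-point function of $u,u'$ in the state $\f$, first in $\B$ and then from \eqref{eq:eta}. By sesquilinearity we may take $u,u'$ real.

For a quasi-primary vector $w\in\hat Q_k$ of $\B$ put
\[
w\{s\}=\kappa'(s)^ke^{i\kappa(s)L_{-1}}w,\qquad w^{(n)}=\partial_s^nw\{s\}|_{s=0}.
\]
Then $w^{(n)}$ equals $(iL_{-1})^nw$ plus vectors of lower energy. So there is a unique decomposition
\[
Ru=\varepsilon(u)\Phi+\sum_{k\ge1,\ k+n\le h}w_{k,n}(u)^{(n)},\qquad w_{k,n}(u)\in\hat Q_k .
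\]
Call $d=h-k-n$ the depth of a term. By Proposition \ref{pr:W} the top component of $Ru$ is the quasi-primary vector $Wu$. Hence \emph{the only term of depth zero is $w_{h,0}(u)=Wu$}.

Let $a\ne0$ be small, $\l=|a|/3$ and $g=\d_\l^{-1}g_a\d_\l$. Then $g$ is close to $\tau_{\pm3}$, so $gI_1\subset I_1'$. For $x,x'\in\A(I_1)$, Lemma \ref{le:jet}(b) gives
\[
\f\bigl(\tau_a(\d_\l x)^*\,\d_\l x'\bigr)=\<\hat U(q^{-1}gq^{-1})\hj(\iota_\l x),\hj(\iota_\l x')\>.
\]
We take $x=u^{\mu/\l}(0)$ and $x'=u'^{\mu/\l}(0)$ with $\mu\le\l$, and use \eqref{eq:expansion}. With $M=N-\max(h,h')$ we get
\begin{equation}\label{eq:twopoint}
\f(u^\mu(a)u'^\mu(0))=G(a)+O\bigl(|a|^{-h-h'}(\mu/|a|)^M\bigr),
\end{equation}
where $G(a)=\<\hat U(q^{-1}gq^{-1})\l^{-L_0}Ru,\l^{-L_0}Ru'\>$.

We have $\overline{q^{-1}(y)}=q(y)$ for real $y$, and
\[
\frac{(\kappa(s)-\kappa(s'))^2}{\kappa'(s)\kappa'(s')}=4\sinh^2\frac{s-s'}2 .
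\]
So \eqref{eq:coherent} and \eqref{eq:q} give, for small real $s,s'$,
\[
\<\hat U(q^{-1}gq^{-1})\l^{-L_0}w\{s\},\l^{-L_0}w'\{s'\}\>=\<w,w'\>\Bigl(2i\sinh\frac{a+s-s'}2\Bigr)^{-2k}.
\]
Therefore
\[
G(a)=\overline{\varepsilon(u)}\varepsilon(u')+\sum_{k,n,n'}(-1)^{n'}\<w_{k,n}(u),w_{k,n'}(u')\>\,\partial_a^{n+n'}\Bigl(2i\sinh\frac a2\Bigr)^{-2k}.
\]

Write $G(a)=\sum_{r\ge0}G_r\,(ia)^{r-h-h'}$. Since
\[
\Bigl(2i\sinh\frac a2\Bigr)^{-2k}=(ia)^{-2k}\Bigl(1+\frac k{12}(ia)^2+\cdots\Bigr)
\]
is even, a pair of terms of depths $d,d'$ contributes only to $G_{d+d'},G_{d+d'+2},\dots$. The contributions to $G_2$ are the following.
\begin{itemize}
\item Depths $(0,0)$ give $\frac h{12}\<u,u'\>$.
\item Depths $(0,2)$ require $h=k\le h'-2$, which is excluded. The same holds for $(2,0)$.
\item Depths $(1,1)$ occur only for $h,h'\ge2$. They give $\Gamma(h+h'-2)\<b(u),b(u')\>$, where
\[
b(u)=\sum_{k=1}^{h-1}\frac{i^{\,h-1-k}}{\sqrt{\Gamma(2k)}}\,w_{k,h-1-k}(u).
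\]
\item The constant $\overline{\varepsilon(u)}\varepsilon(u')$ contributes only for $h=h'=1$.
\end{itemize}

It remains to show that $G_2=(-1)^{h-h'}\<u,t_{h'-h}u'\>$. Take $X_\mu$ as in Lemma \ref{le:pairing}, and put
\[
c_r=\iint f_1(s)f_2(s')\,(i(s-s'))^{r-h-h'}ds\,ds' ,
\]
with $f_1,f_2$ chosen so that $c_2\ne0$. Since $\d_\l(u^\mu(s))=\l^hu^{\l\mu}(\l s)$, formula \eqref{eq:twopoint} gives
\[
\f(\d_\l X_\mu)=\sum_{r\le2}\l^rc_rG_r+O(\l^3+\mu^M)
\]
for small $\l,\mu$. We compare this with \eqref{eq:eta}, putting $\eta_0=\omega$:
\[
\sum_{r\le2}\l^r\bigl(\eta_r(X_\mu)-c_rG_r\bigr)=O(\mu^M+\l^3\mu^{-h-h'}).
\]
The left-hand side is a quadratic polynomial in $\l$. Using the bound on $0<\l\le\mu^{h+h'+1}$, we find that its leading coefficient is $O(\mu^{M-2(h+h'+1)}+\mu)$. For large $N$ this shows $\eta_2(X_\mu)\to c_2G_2$. Lemma \ref{le:pairing} completes the proof.
\end{proof}

\begin{theorem}\label{th:domination}
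On $V$ we have $t_0\ge\frac1{12}L_0$.
\end{theorem}
\begin{proof}
Put $P_t=\frac1{2\pi}\int t(s)\,ds=t_0+\frac12(t_1+t_{-1})$. Integrating \eqref{eq:three} by residues, we get
\[
\<u[z],P_tu'[z']\>=\frac{m_{hh'}\<u,t_{h'-h}u'\>}{(i(\bar z-z'))^{h+h'+1}},\qquad
\<u[z],Pu'[z']\>=\frac{2h\<u,u'\>}{(i(\bar z-z'))^{2h+1}},
\]
where the second formula comes from \eqref{eq:coherent}. Here $m_{hh}=2$, $m_{h,h\pm1}=1$, and $m_{hh'}=0$ otherwise. So only the matrix elements computed in Lemma \ref{le:gram} occur.

Let $\psi=\sum_lu^l[z_l]$ be a finite sum with $u^l\in Q_{h_l}$. For $p>0$ put
\[
\varepsilon(p)=\sum_{h_l=1}p\,e^{ipz_l}\varepsilon(u^l),\qquad b_h(p)=\sum_{h_l=h}(-p)^he^{ipz_l}b(u^l)\quad(h\ge2).
\]
From $\Gamma(r)(i(\bar z-z'))^{-r}=\int_0^\infty p^{r-1}\overline{e^{ipz}}e^{ipz'}dp$ we obtain
\[
\<\psi,(P_t-\tfrac1{12}P)\psi\>=\int_0^\infty\Bigl(|\varepsilon(p)|^2+\sum_{h,h'\ge2}S_{hh'}\<b_h(p),b_{h'}(p)\>\Bigr)dp ,
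\]
where $S_{hh'}=m_{hh'}\Gamma(h+h'-2)/\Gamma(h+h'+1)$. This matrix is symmetric and tridiagonal, with
\[
S_{hh}=\frac2{2h(2h-1)(2h-2)},\qquad S_{h,h+1}=\frac1{(2h+1)2h(2h-1)} .
\]
We compute
\[
\frac{4S_{h,h+1}^2}{S_{hh}S_{h+1,h+1}}=\frac{4h^2-4}{4h^2-1}<1 .
\]
Splitting each diagonal entry in halves thus exhibits $S$ as a sum of positive blocks. Hence the integrand is nonnegative.

Each $\H_n$, $n\ge1$, is spanned by derivatives of the $u[z]$ at $z=i$. The kernels are analytic and $P_t$ is symmetric on $\D$, so the inequality $P_t\ge\frac1{12}P$ passes to these derivatives. For $\psi\in\H_n$ it reads $\<\psi,t_0\psi\>\ge\frac n{12}\|\psi\|^2$. Finally $t_0\Omega=0$.
\end{proof}

\section{The stress-energy tensor}
\subsection{The conformal vector}
We call a real $e\in Q_2$ with $e_0e=2e$ a {\bf Virasoro vector}. For such a vector $e_2e=\|e\|^2\Omega$, and skew-symmetry gives $e_1e=0$ and $e_{-1}e=L_{-1}e$. By \eqref{eq:comm}, the $e_n$ form a unitary representation of the Virasoro algebra with central charge $2\|e\|^2$. As in the coset construction, the operators
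\[
L'_k=L_k-e_k,\qquad k=0,\pm1,
\]
commute with all $e_n$ and form a unitary representation of $\mathfrak{sl}_2$. Both $e_1$ and $L'_1$ are locally nilpotent on $V$. So $V$ is a sum of unitary lowest weight modules for either copy of $\mathfrak{sl}_2$, and in particular $e_0\ge0$ and $L'_0\ge0$.

\begin{proposition}\label{pr:conformal}
Suppose that a real $t\in Q_2$ satisfies $t_0\ge\alpha L_0$ with $\alpha>0$. Then there is a Virasoro vector $e$ with $e_k=L_k$ for $k=0,\pm1$.
\end{proposition}
\begin{proof}
Nonzero Virasoro vectors with mutually commuting modes are orthogonal. Hence there is a maximal family of them, which is finite and possibly empty. Let $e$ be its sum, and let $Z=\ker e_0$ and $Z_n=Z\cap\H_n$.

For $v\in Z$, positivity of $e_0$ gives $e_nv=0$ for $n\ge-1$. So the modes of $v$ commute with those of $e$, and likewise with those of each member of the family. It follows that $Z$ is a vertex subalgebra, invariant under the $L_k$. Taking adjoints shows that $Z\cap Q_h$ is spanned by real vectors. By maximality, $Z$ contains no nonzero Virasoro vector.

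\medskip
\emph{Step 1: $t$ is orthogonal to $Z_2$.}
A real unit vector $u\in Z_1$ would generate a $U(1)$-current, with Virasoro vector $\frac12u_{-1}u\in Z$. So $Z_1=0$. Then $Z_2\subset Q_2$, and by skew-symmetry the product $v_0w$ on $Z_2$ is commutative.

For real $u,v,w\in Z_2$, the number $\<u,v_0w\>$ is symmetric in $v,w$ and is conjugated by exchanging $u,w$. These two transpositions generate all permutations and their product has order three. So the form is real and totally symmetric.

If this form were nonzero, it would have a positive maximum $\<u,u_0u\>=r$ on the real unit sphere. There $u_0u=ru$, and $2u/r$ would be a Virasoro vector. (This way of finding idempotents is familiar from the Griess algebra \cite{MN}.) So the product on $Z_2$ vanishes.

Now let $u$ be the projection of $t$ onto $Z_2$, which is real. By skew-symmetry and $L_1u=0$,
\[
2\alpha\|u\|^2\le\<u,t_0u\>=\<u,u_0t\>=\<u_0u,t\>=0 .
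\]

\medskip
\emph{Step 2: $L'_k=0$.}
Let $\mathcal C=L_0'^2-\frac12(L'_1L'_{-1}+L'_{-1}L'_1)$. It preserves $\H_2$, and it acts as $m(m-1)$ on a module of lowest weight $m$. By Step 1, $t$ lies in the part of $\H_2$ where $L'_0<2$. Only lowest weights $0\le m<2$ occur there. Hence $t$ is a finite sum of vectors $a\in\H_2$ with
\[
\mathcal Ca=\sigma a,\qquad|\sigma|<2 .
\]

By \eqref{eq:comm} we have $[L'_k,b_n]=(X_kb)_{n+k}$ for all $b\in V$, where
\[
X_{-1}=L'_{-1},\qquad X_0=L'_{-1}+L'_0,\qquad X_1=L'_{-1}+2L'_0+L'_1 .
\]
Since $X_0^2-\frac12(X_1X_{-1}+X_{-1}X_1)=\mathcal C$, we get
\begin{equation}\label{eq:casimir}
[L'_0,[L'_0,a_0]]-\tfrac12[L'_1,[L'_{-1},a_0]]-\tfrac12[L'_{-1},[L'_1,a_0]]=\sigma a_0 .
\end{equation}

Suppose that the representation $L'$ is nontrivial. Then $V$ contains a module of lowest weight $k>0$. It has an orthonormal basis $\psi_0,\psi_1,\dots$ with
\[
L'_0\psi_n=(k+n)\psi_n,\qquad L'_{-1}\psi_n=\sqrt{r_n}\,\psi_{n+1},\qquad r_n=(n+1)(n+2k).
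\]
Put $A(n)=\<\psi_n,a_0\psi_n\>$. The expectation value of \eqref{eq:casimir} in $\psi_n$ is
\[
r_n(A(n+1)-A(n))-r_{n-1}(A(n)-A(n-1))=\sigma A(n),
\]
with $r_{-1}=0$. Summing, we obtain
\[
A(n+1)-A(n)=\frac\sigma{r_n}\sum_{l\le n}A(l).
\]

Choose $\vartheta\in(0,1)$ with $\vartheta(\vartheta+1)>|\sigma|$. If $|A(l)|\le K(l+1)^\vartheta$ for $l\le n$, then
\[
|A(n+1)-A(n)|\le\frac{K|\sigma|(n+2)^{\vartheta+1}}{(\vartheta+1)r_n}\le K\bigl((n+2)^\vartheta-(n+1)^\vartheta\bigr),
\]
provided that $n$ exceeds a bound independent of $K$. By induction $A(n)=O(n^\vartheta)$. Summing over the components of $t$, we find $\<\psi_n,t_0\psi_n\>=o(n)$. This contradicts $t_0\ge\alpha L_0\ge\alpha L'_0$.
\end{proof}

\subsection{Diffeomorphism covariance}
In the following statement, finite multiplicities are no longer a standing assumption.

\begin{theorem}\label{th:main}
For a strongly additive M\"obius covariant net $\A$ and any $\beta>0$, the following are equivalent:
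\begin{itemize}
\item[(a)] $\A$ is diffeomorphism covariant.
\item[(b)] $\A$ satisfies the trace class condition and admits a $\beta$-KMS state.
\item[(c)] $\A$ has finite multiplicities and admits a primary $\beta$-KMS state.
\end{itemize}
\end{theorem}
\begin{proof}
(a)$\Rightarrow$(b). Every diffeomorphism covariant net satisfies the trace class condition \cite[Theorem B]{HT2} and has the geometric KMS state \cite[Section 2.8]{CLTW1}.

(b)$\Rightarrow$(c). The trace class condition implies the split property \cite{BDL}. A KMS state of a split net decomposes into primary ones; see \cite[Theorem 4.5]{TW} and \cite[Section 2.2]{CLTW2}.

(c)$\Rightarrow$(a). By Theorem \ref{th:domination} and Proposition \ref{pr:conformal}, there is a Virasoro vector $e$ with $e_k=L_k$ for $k=0,\pm1$. A unitary positive energy representation of the Virasoro algebra with integer $L_0$ integrates to a strongly continuous projective representation of ${\rm Diff}_+(S^1)$ \cite{GW,TL}; see also \cite[Section 3.2]{CKLW}. Here this representation extends $U$, and we denote it by the same letter. For a real vector field $f$, the operator $e(f)$ is essentially self-adjoint on $V$. The closure $T(f)$ of $\frac1{2\pi}e(f)$ generates the flow of $f$.

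Let ${\rm supp}f\subset I$ and $y\in\A(I)'$. By \eqref{eq:weak}, $y$ maps the core $V$ into the domain of $T(f)$, and $T(f)y=yT(f)$ on $V$. Hence $e^{iT(f)}\in\A(I)$. The group of diffeomorphisms with compact support in $I$ is simple, so it is generated by such flows (cf.\ \cite[Section 5.2]{CLTW2}). Thus $U(\gamma)\in\A(I)$ for every $\gamma$ in this group. By locality and inner continuity, a diffeomorphism fixing $I$ pointwise acts trivially on $\A(I)$.

It remains to check covariance. After composing with a M\"obius map, we may assume that $\gamma I=I$. For an interval $K\Supset I$, choose $\gamma_1$ with compact support in $K$ which agrees with $\gamma$ on $I$. Then
\[
\Ad U(\gamma)(\A(I))=\Ad U(\gamma_1)(\A(I))\subset\A(K).
\]
By outer continuity $\Ad U(\gamma)(\A(I))\subset\A(I)$. The same holds for $\gamma^{-1}$, so we have equality.
\end{proof}

\begin{rem}
Strong additivity cannot be omitted. The nets of the derivatives of the $U(1)$-current satisfy the trace class condition and are not diffeomorphism covariant \cite{GLW,Koester}. On the real line they are translation covariant subnets of the $U(1)$-current net, so they inherit KMS states from it. The step which fails is Proposition \ref{pr:W}: the top component of $Ru$ is a derivative, and not a quasi-primary vector.
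\end{rem}

\begin{rem}
The constant in Theorem \ref{th:domination} has a thermal meaning. Applied to the conformal vector, the theorem gives $\lim_{\mu\to0}\f(e^\mu(0))=\<t,e\>=\frac12\<e,t_0e\>\ge c/24$. After dividing by $2\pi$ and restoring $\beta$, the bound is $\pi c/12\beta^2$, the energy density of the geometric state. The states of lower energy density found in \cite[Section 5.3]{CLTW2} live on ${\rm Vir}_c$ with $c>1$, which is not strongly additive \cite{BS}.
\end{rem}

\begin{rem}
We have not decided whether, for a strongly additive net, the existence of a primary KMS state already implies finite multiplicities.
\end{rem}

\end{document}
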